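# Concurrent Union Find with Sublogarithmic Amortized Work

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many parallel graph algorithms rely on a union find data structure which is shared by asynchronous processes. The best known wait-free implementations, due to Jayanti and Tarjan, spend $\Theta(\log n)$ amortized steps per operation when the numbers of elements, operations and processes are all $n$. Jayanti and Tarjan proved that their bound is optimal for symmetric algorithms and conjectured that it is optimal for all algorithms. We disprove this conjecture. Our main contribution is a linearizable and wait-free algorithm which uses single-word compare-and-swap and spends $O((\log n)^{1-c})$ expected amortized steps per operation, for a constant $c>0$. The bound holds against an adversary who sees all coin flips and controls both the schedule and the operations.

## 1 Introduction

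A union find data structure maintains a partition of $n$ elements while sets are being merged. It is used to compute connected components, spanning trees and strong components. Since the graphs in these applications can be very large, one would like many processes to share the data structure without ever waiting for each other.

Sequentially, the amortized cost of an operation is an inverse Ackermann function $\alpha$ [19]. For $m$ operations by $p$ asynchronous processes, Jayanti and Tarjan [14] obtained wait-free algorithms with total work
$$O\Big(m\Big(\alpha\big(n,\tfrac{m}{np}\big)+\log\big(\tfrac{np}{m}+1\big)\Big)\Big).$$
They proved a matching lower bound for a class of symmetric algorithms and conjectured that the bound is "tight for the problem" [14, Section 1]. The known lower bound for general algorithms has a double logarithm in place of the logarithm [15].

Two obstacles make the conjecture plausible. *First,* the adversary can send all processes along the same path of a tree, so that compressing the path afterwards comes too late. *Second,* if the pending merges form an expander, most of them remain pending while the sets double in size logarithmically many times. Merging faster requires cooperation, and the adversary can stall precisely those processes which are about to do something useful.

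### 1.1 Our Contributions

We show that both obstacles can be overcome.

**Theorem 1.** *There is a randomized implementation of union find from read, write and single-word compare-and-swap which is linearizable and bounded wait-free in every execution. For all $2\le p\le n\le m$, its expected work against a strong adaptive adversary is $O(m(\log n)^{1-1/250})$.*

This improves on [14], and contradicts the conjecture, whenever $\log(np/m)$ grows faster than $(\log n)^{1-1/250}$. In particular, it does so for $p=n=m$.

Our algorithm handles pending merges in batches. It contracts a sample of each batch along random walks which end in random leaders. We show that walks of length $t$ either enlarge many sets by a factor $2^{\Omega(t)}$ or finish a $1/\mathrm{poly}(t)$ fraction of the merges. The contraction takes only $O(\log t)$ rounds, and it survives when the adversary suppresses a small fraction of each round.

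The result is asymptotic, and we did not optimize the exponent. The algorithm uses polynomial memory and fixed tables which depend only on $n$ and which we obtain by the probabilistic method. A single operation can take polynomially many steps.

### 1.2 Organization

Section 2 contains the model and a reduction. Section 3 shows how processes compute in rounds, and Section 4 presents the forest which stores the sets. We develop the contraction procedure in Section 5 and prove Theorem 1 in Section 6. Sections 7 and 8 discuss related work and open questions.

## 2 Model

Initially, the $n$ elements form singleton sets. The operation $\mathrm{find}(x)$ returns the representative of the set of $x$. The operation $\mathrm{unite}(x,y)$ merges the sets of $x$ and $y$ if they differ, and the implementation chooses the new representative.

The shared memory consists of $n^{O(1)}$ initially blank words of $O(\log n)$ bits. A *step* is a read, write or compare-and-swap (CAS) of one word, and the *work* is the total number of steps. Local computation is not counted. A word is *write-once* if it is only changed by a CAS which expects a blank. The adversary sees all past coin flips, chooses the operations, and decides who takes the next step.

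An implementation is *linearizable* if each operation appears to take effect at one moment between its call and its return. It is *bounded wait-free* if each operation returns within a bounded number of its own steps.

Logarithms are binary and $n$ is sufficiently large. We set
$$T=\lceil(\log n)^{1/250}\rceil,\quad B=2^T,\quad A=2^{T^3},\quad g=T^{12},\quad t=T^{40},\quad H=\Big\lceil\frac{\log n}{T^3}\Big\rceil,\quad R=\frac{\log n}{T}.$$
Our goal is work $O(mR)$. Note that $B$ exceeds every fixed power of $\log n$. We write *w.h.p.* for probability $1-n^{-\omega(1)}$. The randomized parts of our algorithm never take more than $O(n^6)$ steps in total (Section 6.3), so we can take union bounds over a whole execution.

**Reducing the number of merges.** The following lemma allows us to spend $2^{O(t)}$ additional steps on every merge.

**Lemma 2.** *Suppose a linearizable, bounded wait-free implementation has expected work $O(mR)+(k+1)2^{O(t)}$ whenever at most $k$ operations merge two sets. Then Theorem 1 holds.*

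*Proof.* We put $a=\Theta(t)$ ranks in front of the given implementation. For each element $x$ and each $i<a$ there are write-once words $\mathrm{next}_i[x]$ and $\mathrm{up}_i[x]$. All elements start with rank $0$, and $x$ reaches rank $i+1$ when $\mathrm{up}_i[x]=x$. To *climb* from $e$, start at $(e,0)$ and replace $(x,i)$ by $(\mathrm{up}_i[x],i+1)$ until this word is blank or $i=a$.

A find climbs and returns the element it reaches, or calls the given find if it reaches rank $a$. A unite climbs to $(x,i)$ and $(y,j)$, where $(i,x)\le(j,y)$ lexicographically. It returns if $x=y$, and it calls the given unite if $i=a$. Otherwise, if $i<j$, it tries to set $\mathrm{up}_i[x]=y$, and if $i=j$, it tries to set $\mathrm{next}_i[x]=y$ and *resolves* $x$. Then it resumes climbing.

To resolve $x=x_0$, follow the $\mathrm{next}_i$ pointers $x_0,x_1,\dots$, marking any blank pointer as an *end*. Two rounds of Cole–Vishkin color reduction [11] look two pointers ahead and properly color these elements with $O(\log\log n)$ colors. Call an element *rising* if it has a successor which is an end or has a larger color. Let $x_s$ be the first element which is an end, or which is not rising although $x_{s-1}$ is. The colors before it first fall and then rise, so $s=O(\log\log n)$. Try to set $\mathrm{up}_i[x_s]=x_s$. Then, for $j=s-1,\dots,0$, try to copy $\mathrm{up}_i[x_{j+1}]$ to $\mathrm{up}_i[x_j]$.

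Setting $\mathrm{up}_i[x]\ne x$ merges the set represented by $x$ into a set of higher rank. At this moment we linearize the responsible unite. For a copy, this is the unite which wrote $\mathrm{next}_i[x]$, and it is still pending. All other operations are linearized at their last read or inside the given implementation.

Every iteration of a unite gains a rank, so the overhead is $O(a\log\log n)=O(R)$. An element which reaches rank $i+1$ has a rising predecessor of rank $i$, and rising elements never reach rank $i+1$. Hence at most $n/2^a$ elements reach rank $a$. For large enough $a$, this gives $(k+1)2^{O(t)}=O(n)$. ∎

## 3 Computing in Rounds

In this section, we let asynchronous processes simulate a sequence of parallel rounds. Small computations are completed exactly. Large ones are completed up to a small fraction chosen by the adversary.

### 3.1 Programs

A *program* of depth $d$ and width $w$ has $d$ layers of at most $w$ instructions. An instruction inspects $O(1)$ results of earlier layers. It may then read a word, apply a CAS or draw random bits, and it stores its result in a write-once word. No word will ever return to an earlier value, and every CAS will expect a value which its word has already held. Thus, repeating an instruction has no further effect.

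We execute programs with a variant of the To-Do tree of Alistarh et al. [2].

**Lemma 3.** *Programs can be executed so that a call returns only when the program is complete. W.h.p., $N$ calls take $O(d(N+w+\log^2 n)\log^2(2w))$ steps in total, even if some calls are abandoned.*

*Proof.* We run the layers in order. The instructions of a layer are the leaves of a balanced binary tree. Each node points to an immutable record which describes a set of unfinished leaves below it by a count and two child records.

A *pass* reads the root and finishes the layer if the count is zero. Otherwise it draws a uniformly random leaf from the root's set, executes it and marks it finished. Then it refreshes each ancestor twice, bottom-up. A refresh reads the node, reads its children, and installs a new record by CAS. If both attempts fail, the second successful competitor read the children after our first attempt began [1]. Hence the sets only shrink, and a completed pass has removed its leaf from the root.

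Consider the period in which the root's count lies in $[2^i,2^{i+1})$, and let $U$ be the root's last set in this period. A pass which draws from $U$ cannot be completed in the period. So at most $N$ passes of the period draw from $U$. On the other hand, for any fixed $U$ with $|U|\ge 2^i$, a draw from a superset of size below $2^{i+1}$ hits $U$ with conditional probability at least $1/2$. By Azuma's inequality and a union bound over the at most $2^w$ sets $U$, the period has $O(N+w+\log^2n)$ passes w.h.p. There are $O(\log 2w)$ periods, and a pass takes $O(\log 2w)$ steps. ∎

**Seeds.** Our programs use randomness only in the following way. Some data of $n^{O(1)}$ bits is fixed, then a string of $n^{O(1)}$ random bits is drawn, and w.h.p. the string is good for the data. As in Newman's theorem [18], a Chernoff bound and a union bound over all data give a fixed list of $n^{O(1)}$ strings of which at most an $n^{-20}$ fraction is bad for any data.

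A *seed* is a random index into this list and fits into a word. With probability $1-O(n^{-14})$, every seed drawn by any process is good for the data fixed before it was drawn. So it does not matter which of the competing seeds the adversary lets win. We therefore analyze seeds as truly random strings.

### 3.2 Rounds

A shared *clock* holds the number of the current round. A round begins with a *control program* of depth $O(T)$ and width $2^{O(T)}$. This program reads the previous round's *descriptor*, may sample the memory using a seed, and writes the new descriptor. Finally, it draws the seed of the round.

The descriptor specifies a *precision* $q\ge T$ and $M\ge1$ *tasks*. Each task is a program of width $2^{O(q)}$ and depth $d\le\log n$, where $d=O(q)$ unless we say otherwise.

Let $\varepsilon=2^{-60q}$. We fix $M$ lists of $16/\varepsilon$ tasks, called *committees*, such that any $\lceil M/2\rceil$ committees together miss fewer than $\varepsilon M/4$ tasks. Random lists violate this with probability at most $4^Me^{-2M}<1$. A committee is executed as the following program, which uses a shared counter.

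1. Run the committee's tasks in parallel.
2. Read the clock and stop if the round is over. Otherwise, mark these tasks *valid*.
3. Read the counter and store its value in the write-once *ticket* of each of these tasks.
4. Read the counter's value $c$, try to change it from $c$ to $c+1$, and then draw a seed.
5. Sample $\lceil\varepsilon^{-2}\log^2n\rceil$ tasks. If at least a $1-\varepsilon/2$ fraction of them have a ticket at most $c$, end the round by a CAS on the clock.

A *helper* calls the control program and then repeatedly calls uniformly random committees. It checks the clock before every step and leaves the round when the clock has changed.

**Lemma 4.** *W.h.p., all but $\varepsilon M$ tasks are valid when the round ends, and $N$ helpers spend $O(N(d+q)q^2)+M2^{O(q)}$ steps on the round.*

*Proof.* When the seed in Step 4 is drawn, the counter exceeds $c$. So every task which ever obtains a ticket at most $c$ is already valid. If fewer than $(1-\varepsilon)M$ tasks are valid at that time, Step 5 fails w.h.p. This proves the first claim.

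Call the first $\lceil M/2\rceil-1$ committees which complete Step 3 *early*. When any other committee starts Step 4, more than $(1-\varepsilon/4)M$ tasks have tickets, so w.h.p. its completion ends the round. Hence each helper draws at most one committee which is not early. A draw avoids any fixed set of fewer than $M/2$ committees with probability at least $1/2$. As in Lemma 3, there are $O(N+M+\log^2n)$ draws w.h.p. Summing Lemma 3 over the committees gives the bound. ∎

We call $(d+q)q^2$ the *overhead* of the round.

Each round writes its outputs to fresh words, labeled with the writing task. Later rounds treat an output as blank unless its writer is valid. A task which is unfinished at the end of its round never becomes valid. Thus, at that time each output word is of one of three kinds:

- *good*: its writer is valid;
- *blank*: it will always be treated as blank;
- *doubtful*: it was written by one of the at most $\varepsilon M$ other tasks.

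In the analysis, an array consists of its good entries, and a task which depends on a doubtful entry counts as an error.

### 3.3 Random Joins

Consider an array of *requests* and an array of *offers*, both of length $M\ge2^t$ and written with precision $q\le5g$. Every nonblank entry has a *key*. Every request also has a *name*, which determines its key and is by default its position. Let $\delta=2^{-20q}$. A request is *admissible* if its key has at most $1/\delta$ times as many requests as offers and its name has at most $\delta^3M$ requests.

**Lemma 5.** *Two rounds of precision $q$ implement the following join. Each name is independently assigned a uniformly random offer with its key, if one exists. W.h.p., for all but $\delta M$ admissible requests, the request's task returns this offer whenever it is executed. It also returns the number of offers with this key up to a factor $2^{O(q)}$.*

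*Proof.* Note that $\varepsilon=\delta^3$. In the first round, for each $j\ge0$ with $2^j\le2M/\varepsilon$, each offer is written to a random one of $2^j$ write-once cells reserved for its key and $j$. In the second round, each name selects $\varepsilon^{-2}$ random cells of its key for each $j$. A request reads the cells of its name and returns the first nonblank one in order of decreasing $j$, together with the estimate $2^j$.

Consider a key with $b\ge1$ offers and call $j$ *sparse* if $2^j\ge b/\varepsilon$. At the end of the first round, let $e$ count, over all sparse $j$, its offers which are not in a good cell and its nonblank cells which are not good copies of an offer. At a sparse $j$, an offer collides with an earlier one with conditional probability at most $\varepsilon$. Each collision, invalid task and doubtful input contributes $O(1)$ for each $j$. So w.h.p. the values $e$ of all keys sum to $O(\varepsilon M\log n)$.

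Now fix the first round and suppose $e\le b/2$. At the least sparse $j$, at least an $\varepsilon/4$ fraction of the cells are good. So a name meets a nonblank cell at a sparse $j$ with probability at least $1-\varepsilon$. It meets one with $2^j>b/\varepsilon^3$ with probability $O(\varepsilon)$. Given $j$, its first nonblank cell is uniform among the nonblank cells. We can therefore couple its answer with a uniform offer so that it fails with probability $O(\varepsilon+e/b)$. This bound is trivial if $e>b/2$.

A key has at most $b/\delta$ admissible requests, so $O(\delta^2M\log n)$ admissible requests fail in expectation. Names are independent and each carries at most $\delta^3M$ of them. Hoeffding's inequality finishes the proof. ∎

## 4 A Shallow Forest

We store the sets in a forest. In round $r$, tasks may *attach* a root to another root. Let $\mathcal F_r$ be the forest of all attachments made by tasks of rounds before $r$, including those which a delayed process performs later. As in Blum's trees [9], we keep paths short by redirecting the pointers of the topmost nodes. The forest ignores the validity marks of Section 3.2, and all statements in this section hold in every execution.

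### 4.1 Linking

Each element has one state word.

A root stores a round, a *role* and a reference to a *summary*. The role is *stay*, *go to $c$* or *idle*. The summary is an immutable list of pairs $(y,h)$, where $h$ is the *height* of the element $y$. Initially, $x$ is idle in round $0$ and has summary $\{(x,0)\}$.

A non-root stores the round in which it was attached, a pointer and a *stamp*. A pointer with stamp $r$ will lead to the element's root in $\mathcal F_{r+1}$.

To *attach* $x$ in round $r$, we change its state by CAS from role "go to $c$" in round $r$ to pointer $c$ with stamp $r$. To *fence* $x$, we change this role to idle instead.

For each root $c$, round $r$ and height $h\le H$ there is an *inbox* of write-once slots indexed by $\mathbb F^2$, where $\mathbb F$ is a field of size between $A\log n$ and $2A\log n$. The slots of an element $x$ form the graph of the polynomial whose coefficients are the bits of $x$ [16]. Two elements share at most $\log n$ slots. Hence it takes at least $A$ other elements to occupy all slots of $x$.

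**Link$(x,c)$ in round $r$.**

1. *Enter* $x$ with role "go to $c$" and $c$ with role stay. To enter an element, repeat the following three times. Read its state, and do nothing unless it is a root of a round $r'<r$. Read the clock, and stop unless it is $r$. If the old role is stay, obtain a new summary by settling the element for round $r'$. Try to install round $r$, the role and the summary by CAS.
2. Read both states and then the clock. Continue only if both states have round $r$ and the desired roles, and the clock is $r$.
3. Let $h$ be the largest height in the summary of $x$. Try to put $x$ and its summary into each of its slots in inbox $(c,r,h)$.
4. Try to attach every occupant of these slots.
5. If all these slots hold elements attached in round $r$, try to attach $x$.

A call *succeeds* if a final read shows that $x$ was attached to $c$ in round $r$.

**Settle$(c,r)$.**

1. Close all blank slots of the inboxes $(c,r,\cdot)$. Fence all occupants which still have their role of round $r$. Then determine which occupants were attached in round $r$.
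2. Take the union of their summaries and the summary of $c$. If some height occurs at least $A$ times, let $h$ be the largest such height and delete all pairs of height at most $h$. If this deletes the pair of $c$, add $(c,h+1)$. The result is the new summary.
3. For each remaining element $y$ which came from an occupant's summary, set the write-once word $\mathrm{hist}[y][r]$ to $c$. If the stamp of $y$ is below $r$, change its pointer to $c$ with stamp $r$.

Settle$(c,r)$ only runs after round $r$, and Step 1 ensures that all of its executions compute the same summary.

An element's round never decreases, and its role within a round cannot change between stay and go. Thus, the attachments of round $r$ form disjoint stars on the roots of $\mathcal F_r$.

**Lemma 6.** *Let $\sigma$ be the summary in a state of $x$ with round $r$.*

1. *Each height occurs at most $A$ times in $\sigma$, and all heights are at most $H$.*
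2. *Every element of $\sigma$ other than $x$ has been made to point to $x$.*
3. *From every other element of the tree of $x$ in $\mathcal F_r$, some $(y,h)\in\sigma$ is reached along at most $2h$ pointers, which never change once they are set.*

*Link has depth $O(T^3)$ and width $A^{O(1)}$. It succeeds if $x$ and $c$ are roots of $\mathcal F_r$, all calls of round $r$ agree on their roles, and the call finishes within round $r$.*

*Proof.* We use induction over the executions of Settle. The bound of $A$ pairs per height and Part 2 follow from its Steps 2 and 3. The sum of $A^h$ over a summary is at most the size of the tree, since a deletion removes at least $A^{h+1}$ and adds at most this amount. This bounds the heights.

For Part 3, consider a root attached to $c$ which is not an occupant. All its slots were taken by attached elements, so at least $A$ attached occupants have the same largest height as it has. Hence all its heights are at most the value $h$ in Step 2, and we may regard its pairs as deleted. Now consider an element which reached a deleted pair. Within $2h+2$ pointers it reaches its old root or $c$, whichever first belongs to the new summary, and that element has height at least $h+1$. Deleted elements other than $c$ never return to a summary.

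By Part 1, Link handles $A^{O(1)}$ items, using a constant number of prefix sums. For the last claim, consider an element which is being entered. A delayed attempt to enter it for an earlier round expects a state read before round $r$. So its state changes at most twice in round $r$ before it has round $r$: once by such an attempt and once by a fence. Three attempts therefore suffice. During round $r$, no slot of this round is closed and no role of this round is fenced, so Steps 3–5 attach $x$. ∎

### 4.2 Queries

A slow process should not have to chase a root which keeps moving. We therefore answer queries with respect to a fixed round.

**Root$(e,r)$**, for a round $r$ which has begun. Start at $z=e$ and repeat:

1. Read the state of $z$. If it has role go in a round before $r$, fence it and read it again.
2. If $z$ is a root or was attached in a round at least $r$, return $z$.
3. If the stamp is below $r$, move to the target of the pointer.
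4. Otherwise, return $\mathrm{hist}[z][r-1]$ if it is set. If it is blank, *report* the stamp plus one.

**Lemma 7.** *Root$(e,r)$ takes $O(H)$ steps. It returns the root of $e$ in $\mathcal F_r$ or reports a round $r'>r$ which has begun. In the latter case, Root$(e',r')$ returns a root for every $e'$ in the tree of $e$ in $\mathcal F_r$.*

*Proof.* By Step 2 of Link, an element is only attached in a round if it had its role before that round ended. Thus, an element which is a root after Step 1 is never attached in a round before $r$. Together with the meaning of the stamps, this shows that the returned value is correct.

Let $c\neq e$ be the root of $e$ in $\mathcal F_r$, and consider the last round before $r$ in which $c$ gains a child. The root $x$ of $e$ at the start of that round is $c$ or is attached to $c$. By Lemma 6, the search reaches the summary of $x$ within $2H$ moves. After that it can only visit $x$ and $c$.

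Suppose $r'$ is reported. Then the search saw a pointer written by some Settle$(c',r'-1)$, so round $r'$ has begun. Moreover, the tree of $e$ and $e'$ was attached to $c'$ in round $r'-1$. If Root$(e',r')$ reaches Step 4 at $z$, then $z$ belongs to that tree and was redirected by a later Settle. So $z$ survived Settle$(c',r'-1)$, which was completed before and has set $\mathrm{hist}[z][r'-1]$. ∎

A find reads the clock $r$ and calls Root, repeating the call once if a round is reported.

The test Same$(x,y)$ reads the clock $r$ and calls Root for both elements. If either call reports a round $r'$, it repeats both calls with $r'$. It answers yes if both return the same root. By Lemma 7, a yes is correct for $\mathcal F_r$ or $\mathcal F_{r'}$, and a no is correct for $\mathcal F_r$.

## 5 Contracting Many Pairs at Once

We now show how to carry out most of a given collection of merges.

**Proposition 8.** *Consider an array of length $S$, where $2^t\le S\le n^{O(1)}$, whose nonblank entries are pairs of elements. There is a sequence of rounds after which, w.h.p., the two elements lie in the same tree for all but $O(S/B^7)$ pairs. With at most $N$ helpers per round, it takes $O(NR)+S2^{O(t)}$ steps w.h.p. In every execution, Link$(x,c)$ is only called if one of the pairs connects the trees of $x$ and $c$.*

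We first analyze an ideal random contraction (Section 5.1). Then we compute it in the presence of errors (Section 5.2) and iterate it (Section 5.3).

### 5.1 Ideal Plans

Let $\Gamma$ be a multigraph without loops or isolated vertices. Let $P$ be the transition matrix of its random walk and $\pi$ the stationary distribution proportional to the degrees. A plan has parameters $(\lambda,\theta)$, which are either $(1/2,1)$ or $(1-1/t,2^{-i})$ with $i\in\{0,\dots,t\}$. The *stopped walk* ends with probability $1-\lambda$ before each step. Its endpoint is distributed according to
$$G=(1-\lambda)\sum_{s\ge0}\lambda^sP^s.$$

Put each vertex into a set $L$ of *leaders* independently with probability $\theta$, and let
$$\varphi=1+\mathbf 1_L/\theta,\qquad \psi=G\varphi=(1-\lambda)\varphi+\lambda P\psi,\qquad f(v)=\pi(v)\psi(v).$$
In an *ideal plan*, each vertex $v$ then independently points to $u$ with probability
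$$Q(v,u)=\lambda P(v,u)\psi(u)/\psi(v),$$
and becomes a *sink* with the remaining probability. If the pointers lead from $v$ to a sink, this path is the *trajectory* of $v$. The vertices whose trajectories end in a given sink form its *cluster*.

Until a vertex repeats, following the pointers is the same as running the Markov chain $Q$. From the definitions and reversibility, we get
$$\psi\ge1,\qquad \mathbb E\,\psi(v)=2,\qquad fQ=\lambda f,\qquad Q(1/\psi)=\lambda/\psi. \tag{1}$$
Consider a simple path from $v$ to $c$ which has probability $\omega$ under the stopped walk from $v$. By telescoping,
$$\Pr[\text{this path is the trajectory of }v\mid L]=\omega\,\varphi(c)/\psi(v). \tag{2}$$

The next lemma shows that some plan always makes progress.

**Lemma 9.** *For some choice of parameters, one of the following holds in expectation.*

1. *An $\Omega(t^{-5})$ fraction of the edges have both endpoints in the same cluster.*
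2. *A $\pi$-mass of $\Omega(1)$ lies in clusters whose mass is at least $2^{t/2}$ times that of their sink.*

*Proof.* Let $\kappa=\sum_{u,v}\pi(u)P(u,v)^2$. With parameters $(1/2,1)$, the vertex $u$ points to $v$ and $v$ is a sink with probability $P(u,v)/4$. This gives Part 1 if $\kappa\ge t^{-5}$.

So suppose $\kappa<t^{-5}$ and let $\lambda=1-1/t$. A step of the stationary walk returns to a given earlier position with probability at most $\sum_u\pi(u)\max_vP(u,v)\le\sqrt\kappa$. Hence the stationary stopped walk repeats a vertex with probability at most $\sum_j j\lambda^j\sqrt\kappa\le t^{-1/2}$. Let $G_0\le G$ be the contribution of simple paths to $G$. We will use that
$$\mathbb E[\psi(u)\mid c\in L]\le2+G(u,c)/\theta.$$

Draw $u\sim\pi$ and then, independently, $v\sim P(u,\cdot)$ and $c\sim G(u,\cdot)$. Let $Y=-\log G(u,c)$ and $Y'=-\log G(v,c)$. We distinguish two cases.

*Case 1: $\Pr[Y>t]\ge1/2$.* Take $\theta=2^{-t}$. If $G(u,c)\le\theta$, then by (2) and Jensen's inequality, $c$ is a leader and the sink of $u$ with probability at least $G_0(u,c)/3$. So the clusters of leaders have expected mass at least $1/6-o(1)$. Those which violate the size bound of Part 2 have expected mass at most $2^{t/2}\,\mathbb E\,\pi(L)=o(1)$.

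*Case 2: $\Pr[Y\le t]>1/2$.* We show that $Y'$ is often close to $Y$. Let $\bar Y$ and $\bar Y'$ be these variables truncated at $2t$. Since $PG\le G/\lambda$, the law of $(v,c)$ is at most $1/\lambda$ times the law of $(u,c)$. Hence $\mathbb E[\bar Y'-\bar Y]\le 2t/(t-1)\le3$. Also, $\mathbb E(\bar Y-\bar Y')^+\le\mathbb E\,2^{Y-Y'}\le1$. Together, $\mathbb E|\bar Y-\bar Y'|\le5$.

Each of the events $G_0(u,c)<G(u,c)/2$ and $G_0(v,c)<G(v,c)/2$ has probability $O(t^{-1/2})$. Thus, with probability at least $1/4-o(1)$, neither event occurs, $Y\le t$ and $|Y-Y'|\le20$. For some $i$, these conditions and $\lfloor Y\rfloor=i$ hold with probability $\Omega(1/t)$. Take $\theta=2^{-i}$.

Given $L$, run two independent chains $Q$ from $u$ and $v$. Generate the pointers from the first chain, and then from the second until it meets the first. If both chains are simple and end in $c$, then $u$ and $v$ lie in the cluster of $c$. By (2) and the convexity of $1/(xy)$, they share a cluster with probability at least
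$$\sum_c\frac{G_0(u,c)\,G_0(v,c)}{\theta\,(2+G(u,c)/\theta)\,(2+G(v,c)/\theta)}.$$
Each triple $(u,v,c)$ satisfying our conditions contributes $\Omega(G(u,c))$. Averaging over $(u,v)$ gives Part 1. ∎

A vertex $x$ will receive a share $f(x)$ of the tasks. We must therefore rule out that many trajectories pass through a vertex with a small share. The *load* of $x$ is the $\pi$-mass of the vertices whose trajectories contain $x$.

Let $t'$ be the power of two in $[t^2,2t^2)$. A trajectory $x_0,x_1,\dots$ is *$q$-tame* if $\pi(x_j)\ge2^{-q}\pi(x_i)$ for all $i<j$. It is *safe* if it has fewer than $t'$ edges and each of its vertices $x$ has load at most $2^{3q}f(x)$.

**Lemma 10.** *For $T\le q\le t$, the vertices whose trajectories are $q$-tame but not safe have expected $\pi$-mass at most $t^{O(1)}2^{-q}$.*

*Proof.* Since $\pi\le f$, (1) shows that trajectories with at least $t'$ edges have expected mass at most $2\lambda^{t'}\le2e^{-t}$. Also by (1), $1/\psi$ is a supermartingale along $Q$. So for fixed $i<j$, we have $\psi(x_j)<2^{-q}\psi(x_i)$ with probability at most $2^{-q}$. Discarding these events, a tame trajectory satisfies $f(x_i)\le2^{2q}f(x_j)$ for all $i\le j$.

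Condition on $L$ and on such a trajectory. The pointers outside it remain independent. Another trajectory containing $x_j$ first meets ours at some $x_i$ with $i\le j$. The expected mass which first meets it at $x_i$ is at most $\sum_s(fQ^s)(x_i)\le t f(x_i)$. Hence the expected load of $x_j$ is at most $tt'2^{2q}f(x_j)$. Markov's inequality and a union bound over $j$ finish the proof. ∎

### 5.2 Computing Plans

The adversary could ruin a single plan by suppressing the few tasks near its leaders. We therefore compute $J=2^{2t}$ plans at once, so that every vertex is a leader in its fair share of them.

**Lemma 11.** *Let $q\in\{T,5g\}$. Suppose $\Gamma$ has at least $S/B^8$ edges and is stored with precision $q$ in an array of length $S$. Then $O(\log t)$ rounds of precision $q$, each with $S2^{O(t)}$ tasks, compute $J$ plans and tables of their trajectories. They can be coupled with $J$ independent ideal plans such that the following holds w.h.p. On average over the plans, the vertices whose ideal trajectory is $q$-tame but is not in the table have $\pi$-mass $B^{-\Omega(1)}$.*

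*Proof.* We use arrays of length $M=2^{10t}S$ and identify an array with the measure which gives each entry mass $1/M$. Let $\delta=2^{-20q}$. For a matrix $K$, write $\pi K$ for the measure $\pi(x)K(x,y)$ on pairs. We use two observations.

- If the entries are independent and have $O(SJ)$ possible values, then w.h.p. the array is within $\delta$ of its mean in $\ell_1$. This follows from Hoeffding's inequality and a union bound over all sign vectors.
- Suppose the keys of the offers are within $\Delta$ of a measure $\nu$ in $\ell_1$, and the keys of the requests are within $\Delta$ of a measure bounded by $3\nu$. Then the requests whose keys violate admissibility have mass $O(\Delta+\delta)$.

*Step 1: Walks.* Replicate the oriented edges of $\Gamma$ and apply a join in which all keys are equal. This gives an array $D_0$ within $O(\delta)$ of $\pi P$. To obtain $D_{i+1}$, each entry $(x,y)$ of $D_i$ requests an entry $(y,y')$ of $D_i$ and stores $(x,y')$.

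These arrays are too short to approximate $\pi P^{2^i}$ in $\ell_1$. Instead, we use the norm
$$\|\nu\|_*=\sup_\chi\ \mathbb E\sum_y\Big|\sum_x\chi(x)\nu(x,y)\Big|\le\|\nu\|_1.$$
Here $\chi$ ranges over all random functions with $0\le\chi\le2^t$ and $\mathbb E\chi(x)\le1$ for every $x$. An array of independent pairs is w.h.p. within $O(2^t\sqrt{S/M})\le\delta$ of its mean in this norm. Indeed, it suffices to take a union bound over the functions with values in $\{0,2^t\}$ and over the signs of the inner sums, which gives at most $4^{2S}$ choices.

Let $K_i$ be the stochastic matrix obtained by normalizing the rows of $D_i$, with empty rows filled arbitrarily. Let $\Delta_i$ be $\|\pi K_i-\pi P^{2^i}\|_*$ plus the $\ell_1$-distance of the first marginal of $D_i$ from $\pi$. Taking $\chi=1$ shows that the second marginal is also within $\Delta_i$ of $\pi$. With $U=P^{2^i}$, we have
$$\|\pi K_i^2-\pi U^2\|_*\le\|\pi(K_i-U)K_i\|_*+\|\pi U(K_i-U)\|_*\le2\Delta_i.$$
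For the first term we used that stochastic matrices contract $\ell_1$. For the second, reversibility replaces $\chi$ by $U\chi$, which is again allowed. Lemma 5 now gives $\Delta_{i+1}=O(\Delta_i+\delta)$. Hence $\Delta_i\le t^{O(1)}\delta$ for all $i\le\log t'$.

*Step 2: The measures $f$.* A seed defines leader sets $L_z$ for $z=1,\dots,J$, and thereby $\varphi_z$ and $f_z$. W.h.p., every vertex is a leader in $(1\pm\delta)\theta J$ of them. Each entry of $D_0$ takes its first vertex $x$ and draws $z$ with probability proportional to $\varphi_z(x)$. The resulting *start array* is within $O(\delta)$ of the measure $\varphi_z(x)\pi(x)/(2J)$ on pairs $(z,x)$.

For $i=0,\dots,\log t'-1$, each entry now moves its vertex by a request to $D_i$ with probability $\lambda^{2^i}/(1+\lambda^{2^i})$. With the exact matrices, this is the stopped walk conditioned on taking fewer than $t'$ steps, and the conditioning costs $O(\lambda^{t'})\le\delta$.

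At every stage, the exact measure has the form $3\chi_z(x)\pi(x)/(2J)$, where $\chi_z$ for uniform $z$ is allowed in $\|\cdot\|_*$. So using $K_i$ instead of $P^{2^i}$ changes it by $O(\Delta_i)$ in $\ell_1$. By our two observations, a stage turns an error $\Delta$ into $O(\Delta+\Delta_i+\delta)$. The final array is thus within $t^{O(1)}\delta$ of $f_z(x)/(2J)$.

*Step 3: Pointers.* With probability $1-\lambda$, each position takes its entry $(z,x)$ from the start array and stores $(z,x,\text{sink})$. Otherwise, it takes its entry $(z,u)$ from the final array, requests an edge $(u,x)$ from $D_0$, and stores $(z,x,u)$. By reversibility, the exact version of this measure gives $(z,x)$ mass $f_z(x)/(2J)\le2^{-t}$, and its third coordinate is distributed as the ideal pointer of $x$ in plan $z$.

Join this array with itself, using $(z,x)$ as key and as name, and store the answer in a write-once word for $(z,x)$. Since $2^{-t}\ll\delta^3$, the inadmissible requests have mass $t^{O(1)}\delta$. We couple the answers with the ideal pointers, independently for each name. By Lemma 5 and Hoeffding's inequality, they disagree on names of mass $t^{O(1)}\delta$ w.h.p.

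*Step 4: Trajectories.* We run $\log t'$ doubling rounds. In each of them, a task with name $(z,x)$ concatenates the stored path from $x$ with the stored path from its endpoint, stopping at a sink. It installs a reference to the result in a write-once word for $(z,x)$. These words and the pointers of Step 3 are used whether or not their writers are valid. In every execution, a stored path follows the stored pointers along edges of the input.

Call $(z,x)$ *dead* if its pointer is not the ideal one, or if none of its tasks is valid in the last round of Step 3 or in some doubling round. The dead pairs have mass $t^{O(1)}\delta$ under $f_z(x)/(2J)$. A safe trajectory without dead vertices is computed correctly. By the load bound, the safe trajectories with a dead vertex have average mass at most $2^{3q}t^{O(1)}\delta$. Finally, Lemma 10 and Hoeffding's inequality over the $J$ plans bound the tame trajectories which are not safe. ∎

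### 5.3 Proof of Proposition 8

We first replace each pair by its two roots, in a round of precision $T$ and depth $O(H)$. We drop pairs with equal roots, and we lose pairs whose task is not valid. The remaining pairs form the edges $E$ of a multigraph with degrees $w(v)$. Each edge has two *ends*.

We then run *phases*. Before each phase, a control program estimates $|E|$ within $S/B^8$ and stops if the estimate is below $2S/B^7$. So $|E|\ge S/B^7$ in every phase. Rounds have precision $T$ unless stated otherwise.

Consider a plan on a subgraph $\Gamma\subseteq E$. An edge of $\Gamma$ is *closed* if both its ends lead to the same sink. An end at $v$ is *$\gamma$-promoted* if it leads to a sink to which at least $2^\gamma w(v)$ ends of $\Gamma$ lead. The plan's *$\gamma$-score* is
$$\big(t^5\cdot\#\text{closed edges}+\#\gamma\text{-promoted ends}\big)/|E|.$$
Scores are stable under errors. If $y$ ends lose their trajectories, the clusters which lose more than half of their ends have at most $2y$ ends in total. So the new $(\gamma-1)$-score is at least the old $\gamma$-score minus $O(t^5y/|E|)$.

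**Choosing the graph.** A join of the ends with themselves estimates $\log w(v)$ within $O(T)\le g/4$ at all but $O(S/B^{20})$ ends. An edge is *steep* if its two estimates differ by more than $2g$, and *flat* otherwise. A control program determines by sampling a type which makes up at least $2/5$ of the edges. We claim that in both of the following cases, some ideal plan, restricted to its $q$-tame trajectories, has expected $(4\gamma/3)$-score $\Omega(1)$.

*Steep phase.* Set $\Gamma=E$, $q=T$ and $\gamma=g$, and use the parameters $(1/2,1)$. At least a third of the edges join vertices $v,u$ with $w(u)\ge2^{3g/2}w(v)$. With probability $P(v,u)/4$, the trajectory of $v$ is $(v,u)$. This trajectory is tame, and all $w(u)$ ends at $u$ lead to $u$. The claim follows.

*Flat phase.* Set $q=5g$ and $\gamma=t/4$. Put a flat edge with smaller estimate $a$ into class $\lfloor a/g\rfloor \bmod 10$, and copy each class to its own array with precision $q$. We try all classes and all parameters side by side, bundling their tasks.

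Some class $\Gamma$ has at least $|E|/30$ edges. Along a path of correctly estimated edges in $\Gamma$, the values of $w$ stay within a factor $2^{4g}$. The vertices whose degree in $\Gamma$ is below $w(v)/B$ have stationary mass $O(1/B)$. Thus, the stationary stopped walk avoids these vertices and all wrongly estimated edges with probability $1-O(t/B)$.

By (2), a trajectory is at most twice as likely as the corresponding walk, so the same holds for trajectories. Such a trajectory is $5g$-tame, and its sink has degree at least $2^{-5g}w(v)$ in $\Gamma$, where $v$ is its start. The claim now follows from Lemma 9 and stability.

**Choosing the plan.** We apply Lemma 11. By Hoeffding's inequality and stability, the computed plans for the right class and parameters have average $(4\gamma/3-1)$-score $\Omega(1)$ w.h.p.

For each class and choice of parameters, we sample $B$ plans with a new seed. W.h.p., one of the sampled plans has such a score. For each sampled plan $z$, we copy the sink of each end to an array. A join with keys $(z,\text{sink})$ estimates the cluster sizes within a factor $2^{O(T)}$, with $O(S/B^{19})$ exceptions per plan.

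Using these estimates and those of $w$, a control program samples the $\gamma$-score of every sampled plan and selects the best one. Since $T=o(\gamma)$, the selected plan has $(2\gamma/3)$-score $\Omega(1)$ w.h.p.

**Linking.** Each end with a trajectory $y_d,\dots,y_0$ in the selected plan, where $y_0$ is the sink, gets a task in each of $\log t'+1$ rounds of precision $T^3$. In round $i=0,1,\dots$, the task calls Link$(y_j,y_{j-2^i})$ for all $j\equiv2^i\pmod{2^{i+1}}$, provided that the end's earlier tasks were valid and their calls succeeded.

These earlier calls put $y_{j-1}$ into the tree of $y_{j-2^i}$. So the edge $y_jy_{j-1}$ connects the two linked trees, as required. The index $j$ is the depth of $y_j$ in the plan, so all tasks agree on the roles. By Lemmas 4 and 6, all but $O(S/B^{20})$ of these ends join the tree of their sink.

Finally, we refresh $E$ by calling Root on the old roots. This has depth $O(\log t)$, since attachment rounds increase along pointers and a phase has $O(\log t)$ rounds.

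**Counting the phases.** Let $\bar w(v)\ge w(v)$ be the number of the at most $2S$ input elements, with multiplicity, in the tree of $v$. At most $2S/B^8=o(|E|)$ ends lie at vertices with $w(v)<\bar w(v)/B^8$. Hence each phase removes $\Omega(|E|/t^5)$ edges or multiplies $\bar w$ by at least $2^{\gamma/2}$ for $\Omega(|E|)$ ends.

The latter happens to an end only $O((\log n)/\gamma)$ times. Also, $|E|$ halves only $O(T)$ times. So there are $O(T(t^5+(\log n)/\gamma))$ phases of each type, and in total we lose $o(S/B^7)$ pairs to invalid tasks.

A steep phase has overhead $O(T^9\log t)=O(T^{10})$, and a flat phase has overhead $O(g^3\log t)=O(T^{37})$. The total overhead is
$$O\Big(HT^2+T^{11}\Big(T^{200}+\frac{\log n}{T^{12}}\Big)+T^{38}\Big(T^{200}+\frac{\log n}{T^{40}}\Big)\Big)=O(R),$$
because $R=\Theta(T^{249})$. The remaining terms in Lemma 4 sum to $S2^{O(t)}$. ∎

## 6 The Union Find Algorithm

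It remains to collect the pending unites without knowing how many there are.

### 6.1 The Algorithm

Let $\ell=\lceil7R\rceil+2$. For each level $j=0,\dots,\ell$, the descriptor names a current *board* with $B^j$ write-once slots. It also holds a batch number and an *epoch* number. Each epoch has a write-once word for a *candidate* pair. Operations obtain these values by reading the clock and then the descriptor of the preceding round. Let $X=2^{Ct}$ for a sufficiently large constant $C$.

**Batches.** The rounds are grouped into batches, each of which does the following.

1. A control program estimates, for each level $j<\ell$, the fraction of slots with a timestamp from an earlier round, within $1/(8B)$. The batch's *level* $i$ is the highest level whose estimate is at least $1/(4B)$, or $0$ if there is none. The boards of levels $0,\dots,i$ are *retired* and replaced by blank ones.
2. In the next round, sample $S=2^t\lceil s/X\rceil$ slots of the board of level $i+1$, where $s=B^{i+1}$. Apply Proposition 8 to their contents.
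3. If the epoch has a candidate, find its two roots, link them if they differ, and start a new epoch. This takes two rounds with one task each.

**Operations.** A find works as in Section 4.2. A unite$(x,y)$ performs *laps* until Same$(x,y)$, which it calls before each lap, answers yes. A lap has two parts.

*Registering.* For $j=\ell,\dots,0$, read the names of the current boards of levels $j$ and $j+1$. If $j<\ell$ and the latter is not the board just used, stop registering. Otherwise, try to put $(x,y)$ into uniformly random slots of board $j$ until an attempt succeeds. Then read the clock and write its value as the slot's timestamp. Registering also stops after $20(\ell+1)$ attempts in total.

*Waiting.* Read the batch number $b$. Until batch $b+2$ has ended, alternate between the steps of two threads. The first is a helper for the rounds. The second repeatedly reads the epoch and calls Same$(x,y)$. On yes, the unite returns. On no, it tries to make $(x,y)$ the candidate of that epoch.

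### 6.2 Analysis

**Lemma 12.** *The algorithm is linearizable.*

*Proof.* During round $r$, let the abstract sets be the trees of $\mathcal F_r$, represented by their roots. For each attachment of round $r$, some unite which has already been called connects the two trees. This unite cannot have returned, since its arguments lie in different trees of $\mathcal F_r$. The attachments form stars, so these unites are distinct. We linearize them when round $r$ ends.

By Lemma 7, each find and each positive test is correct for a round which overlaps the operation. We linearize the finds and the remaining completed unites there. ∎

Now suppose that at most $k$ merges occur and that at most $m'$ unites perform a lap. Let $Z$ be the number of laps.

**Lemma 13.** $\mathbb E Z=O(m'+kX+1)$.

*Proof.* We show that most laps are covered by a batch, and that most covered laps are the last lap of their unite.

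Call an attempt *hopeless* if more than half of the slots of its board have been drawn before. Any other attempt draws a new slot with probability at least $1/2$. A drawn slot is either held by a lap or about to be tried by one, so at most $(\ell+1)Z$ slots are ever drawn. Hence there are at most $2(\ell+1)\mathbb EZ$ attempts which are not hopeless, in expectation. Call a lap *unlucky* if it uses up its attempts and none of them is hopeless. The expected number of unlucky laps is at most $\mathbb EZ/10$.

Consider any other lap which waits until the end of batch $b+2$. This batch starts after the lap has registered. We claim that by its end, some board used by the lap is retired. This is clear if the lap reached level $0$ or saw a retirement. Otherwise, it made a hopeless attempt at some level $j$. Then more than $B^j/2$ laps have timestamps on the lap's board of level $j+1$, which is more than a $1/(2B)$ fraction of that board. This is impossible at level $\ell$, because $B^\ell\ge n^7B^2$. So w.h.p. this board is retired at the latest by the next batch which starts.

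Let $i$ be the highest level at which a board used by the lap is retired by then. The lap held a slot at level $i+1$ before it read the name of board $i$. By maximality, the retiring batch has level exactly $i$. It therefore samples from a board which already contains the lap's entry. We say that this batch *covers* the lap.

The *remainder* of a batch consists of the entries which were on the sampled board before the sample was drawn and whose elements are not connected by attachments at the end of the batch. A covered lap is followed by another lap only if its entry is in the remainder. Suppose $a$ attachments are performed during the batch.

*Case 1: $a>s/X$.* Then the remainder has size at most $s<aX$. These batches contribute $O(kX)$ in total.

*Case 2: $a\le s/X$.* At most $n^{2\lceil s/X\rceil}$ partitions arise by at most $s/X$ merges from the partition given by the attachments before the sample. By Hoeffding's inequality, w.h.p. the sample estimates the fraction of unconnected entries within $B^{-7}$ for all of them. By Proposition 8, the remainder has size $O(s/B^7)\le s/B^6$. This is less than one if $i=0$. If $i\ge1$, the retired board of level $i$ has at least $s/(8B^2)$ entries w.h.p. Each board is retired once and each lap has at most $\ell+1$ entries, so
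$$\sum_{\text{batches with }i\ge1}s/B^6\le8(\ell+1)Z/B^4\le Z/10.\tag{3}$$

Altogether, $\mathbb EZ\le m'+\mathbb EZ/5+O(kX+1)$, where the last term also accounts for the events of small probability. ∎

**Lemma 14.** *The laps and the tests between them take $O(m'R)+(k+1)2^{O(t)}$ steps in expectation.*

*Proof.* Registering and testing cost $O(R)$ per lap. Waiting costs a constant times the steps spent as a helper, and each lap helps in at most three batches. By Proposition 8 and the choice of $X$, a batch with $N$ helping laps costs $O(NR+s/B^6+X)$ w.h.p. We must not pay the term $X$ too often.

Suppose the batch's epoch has no candidate when the batch ends. Then no second thread completed a whole unsuccessful iteration within the batch. So each helping lap took $O(H)$ steps in it, and the batch costs $O(NR)$.

A candidate is only proposed after a negative test in its epoch, and its elements are connected when the epoch ends. So every completed epoch contains a merge. Once a candidate exists, the epoch ends within two batches. Hence only $O(k+1)$ batches end with a candidate or are unfinished.

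By (3), the total is $O(ZR+(k+1)X)$ w.h.p., and Lemma 13 finishes the proof. ∎

### 6.3 Proof of Theorem 1

To obtain a bound on the steps in every execution, we add a fallback. A process which has spent $n^5$ steps on laps and the tests between them sets a flag. Laps read the flag before every step, and committees only advance the clock after finding the flag unset. Once the flag is set, the clock therefore advances at most once more. A process which sees the flag can thus mark the clock as halted in its current round $r$ with two CAS attempts.

An operation which sees the halted clock replaces its arguments by their roots in $\mathcal F_r$. No later round exists, so Root does not report. The operation then runs linking by index on a separate array. This deterministic CAS-based algorithm is linearizable and takes $O(n)$ steps per operation [14, Section 4]. Attachments of round $r$ are ignored, and the linearization points of Lemma 12 all precede the halt. So the combined algorithm is linearizable and bounded wait-free, and its laps take $O(n^6)$ steps in every execution.

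The analysis of Section 6.2 applies until the flag is set. A unite which performs a lap cannot return before a merge occurs, so $m'\le\min(m,np)$. By Lemma 14, the laps take $O(n^3)$ steps in expectation. By Markov's inequality, the flag is set with probability $O(n^{-2})$, and the fallback contributes $O(m)$ expected work.

Finds and first tests cost $O(mH)$. Thus, the expected work is $O(mR)+(k+1)2^{O(t)}$, and Lemma 2 proves the theorem. ∎

## 7 Related Work

Wait-free union find was introduced by Anderson and Woll [4]. The work closest to ours is that of Jayanti and Tarjan [14] and of Jayanti, Tarjan and Boix-Adserà [15], discussed in Section 1. Their algorithms are far simpler than ours, take $O(\log n)$ steps per operation, and remain better when $np/m$ is small. Alistarh, Fedorov and Koval [3] compare such algorithms experimentally. The use of deterministic coin tossing for linking, as in Lemma 2, was suggested in [4, 14].

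Our rounds are related to the Write-All problem, in which asynchronous processes must complete all tasks of a given set [2, 10]. For $p$ tasks, this requires $\Omega(p\log p)$ work [10], which is why we only complete small programs exactly. Sampling has been used before to build phase clocks [7], and approximate counters against a strong adversary are also known [6].

In synchronous models, graphs of small diameter or large spectral gap can be contracted in sublogarithmic time, using random leaders or random walks [5, 12, 13, 17]. In contrast, we make no assumption on the graph, may leave a small fraction of its edges uncontracted, and must tolerate adversarial omissions. Our ideal plans combine a Doob transform with the independent pointers of Wilson's algorithm [20]. Case 2 of Lemma 9 adapts the entropy argument for walks from adjacent vertices, see [8].

## 8 Conclusion

We showed that the logarithmic term in the work of concurrent union find is not inherent, even against a strong adversary. For $p=n=m$, the optimal amortized work lies between $\Omega(\log\log n)$ and $O((\log n)^{1-1/250})$, and we leave this gap open.

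Our algorithm relies on fresh randomness, so the conjecture of Jayanti and Tarjan may still hold for deterministic algorithms. It is also open whether $\log n$ can be replaced by $\log(np/m+1)$ in our bound, up to an inverse Ackermann term, and whether linear memory suffices.
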